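\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_+}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bL}{\overline{L}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mL}{\mathcal{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark1}{Remark 1}
\newtheorem*{remark2}{Remark 2}
\numberwithin{equation}{section}

\begin{document}

\title[Endpoint estimates for joint spectral multipliers]{Sharp endpoint estimates for joint spectral multipliers of commuting semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

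\begin{abstract}
We prove that Marcinkiewicz-type joint spectral multipliers of $d$ commuting symmetric sub-Markovian semigroups are of weak type $L\log^{d-1}L$. The underlying measure space is arbitrary, the operators need not act on separate variables, and the constant depends only on $d$ and on the multiplier. The power of the logarithm and the angle of holomorphy are optimal. The theorem extends to mixed systems, in which some of the operators admit non-holomorphic multipliers. We also answer a question of Wr\'obel: Laplace transform type multipliers of the pair $(\mL,A)$, with $\mL$ the Ornstein--Uhlenbeck operator and $A$ an operator with Gaussian heat kernel bounds, are of weak type $(1,1)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $L_1,\ldots,L_d$ be non-negative self-adjoint operators on $L^2(X,\nu)$ with commuting spectral projections. Suppose that the semigroups $e^{-tL_k}$ are contractive on all $L^p$ spaces. For $d=1$, the work of Stein \cite{St} and Cowling \cite{Co} shows that bounded holomorphic functions on a suitable sector are $L^p$ multipliers, $1<p<\infty$. Carbonaro and Dragi\v{c}evi\'c \cite{CD} found the optimal angle $\phi_p^*=\arcsin|2/p-1|$.

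The joint version is due to Wr\'obel \cite[Theorem 3.1 and Corollary 3.2]{W}. The operator $m(L_1,\ldots,L_d)$ is bounded on $L^p$ if $m$ is bounded and holomorphic in the poly-sector of angle $\phi_p^*$ and its boundary values satisfy a Marcinkiewicz condition. Holomorphy can be dropped in those variables for which the operator has a Marcinkiewicz functional calculus. As noted in \cite{W}, the method gives no endpoint estimate. In this article we treat the endpoint $p=1$, at which the sectors become half-planes.

The Euclidean case shows what to expect. Product singular integrals are not of weak type $(1,1)$, but R.~Fefferman \cite{Fe} proved that in two parameters they map $L\log L$ locally into $L^{1,\infty}$. Cowling, Lee, Li and Pipher \cite{CLLP} obtained a global inequality on products of two stratified groups. Wojciechowski \cite{Wo} showed that smooth $d$-parameter Fourier multipliers have $L^p$ norm of order $(p-1)^{-d}$, and Bakas and Parissis \cite{BP} found the endpoint for Fourier multipliers of bounded variation. Joint spectral multipliers on product Hardy spaces were studied in \cite{CDLWY}. All these results rest on a product structure and on the doubling property.

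Without geometric assumptions, the known results concern special operators or maximal functions. Fava \cite{Fa} proved the weak type $L\log^{d-1}L$ of multiparameter ergodic maximal functions. Li, Li and Li \cite{LLL} proved the weak type $(1,1)$ of the Poisson $g$-function on every complete manifold. Ba\~nuelos, Hormozi and Volberg \cite{BHV} did the same for the ratio $L_1(L_1+L_2)^{-1}$ of two commuting sub-Markovian generators.

Our main result is Theorem \ref{thm:main}. Suppose that the semigroups preserve positivity. Let $m$ be bounded and holomorphic in the product of right half-planes, with boundary values satisfying the Marcinkiewicz condition of some order greater than $1/2$. Then
\begin{equation}\label{eq:intro}
\nu\{|m(L)f|>\beta\}\le C\int_X\frac{|f|}{\beta}\log^{d-1}\Big(e+\frac{|f|}{\beta}\Big)\,d\nu,\qquad \beta>0,
\end{equation}
and $C$ depends neither on the space nor on the operators. It follows that the $L^p$ norm of $m(L)$ is $O((p-1)^{-d})$ as $p\to1$. Both exponents are sharp, and the half-planes cannot be replaced by smaller sectors. The theorem also covers mixed systems, under a kernel bound on the operators for which holomorphy is dropped.

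Positivity can be weakened to domination by a commuting positive system. This is automatic for operators acting on separate variables. We do not know whether \eqref{eq:intro} holds for commuting contraction semigroups without such a majorant, and we do not claim that the order $1/2$ is optimal.

There are no rectangles in this setting, and iteration is of no direct help unless $m$ is a product. We argue by duality. Let $P_j$, $j\in\Z^d$, be products of resolvents, and let $\Omega$ be an exceptional set. We apply the Cauchy--Schwarz inequality to a Littlewood--Paley expansion of $\langle m(L)f,h\rangle$ with the weight
$$\frac{1-P_j\one_\Omega}{1+P_j|f|}.$$
The set $\Omega$ is defined by Snell envelopes \cite{Sn}, that is, by optimal stopping. These envelopes have two useful properties. They control the number of times a Markov chain can pass from the region where $P_j|f|$ is large to the complement of $\Omega$. They also satisfy a one-sided commutation relation with the other semigroups, which replaces the product structure.

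Several ingredients have classical antecedents. Extensions of indicator functions serve as cut-offs in the bidisc arguments of Gundy and Stein \cite{GS} and Merryfield \cite{Me}. Square functions are estimated by convexity in \cite{St} and \cite{LLL}. Lemma \ref{lem:square}(ii) is a relative of the weighted inequality of Chang, Wilson and Wolff \cite{CWW}.

In Section \ref{sec:OA} we turn to the pair $(\mL,A)$ of \cite[Section 4]{W}, where $\mL$ is the Ornstein--Uhlenbeck operator and $A$ has Gaussian heat kernel bounds. Wr\'obel showed that certain Laplace transform type multipliers of this pair map $L^1_\gamma(H^1)$ into $L^{1,\infty}$, and asked whether they are of weak type $(1,1)$. Theorem \ref{thm:OA} shows that they are. Its proof is independent of Section \ref{sec:gen}.

\section{Preliminaries}\label{sec:prel}

Let $(X,\nu)$ be $\sigma$-finite, and let $L=(L_1,\ldots,L_d)$ be a system of strongly commuting non-negative self-adjoint operators on $L^2=L^2(X,\nu)$, with joint spectral measure $E$. We write $\R_+=(0,\infty)$, $\Cp=\{\operatorname{Re}z>0\}$, and
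$$m(L)=\int_{\R_+^d}m(\la)\,dE(\la).$$
Products of vectors and inequalities between them are understood coordinatewise, and $\langle s,L\rangle=\sum_ks_kL_k$. We abbreviate $\int g=\int_Xg\,d\nu$ and put $\Phi_k(t)=t\log^k(e+t)$.

Our standing assumption is that there is a strongly commuting system $\bL$ of non-negative self-adjoint operators such that each $e^{-t\bL_k}$ is positivity preserving and contractive on $L^1$ and $L^\infty$, and
\begin{equation}\tag{DOM}\label{DOM}
|e^{-tL_k}f|\le e^{-t\bL_k}|f|,\qquad t>0,\quad k=1,\ldots,d.
\end{equation}
For sub-Markovian semigroups we take $\bL=L$. Examples are commuting reversible Markov generators on a finite set, or a left and a right invariant sub-Laplacian on a unimodular Lie group. Condition \eqref{DOM} also holds for arbitrary symmetric contraction semigroups acting on separate variables. Indeed, each is dominated by its modulus semigroup \cite{Ki,Ku}, which is symmetric and acts on the same variable.

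To include mixed systems, we write $d=n+l$, where $n=0$ and $l=0$ are allowed. For $k\le n$ we put $\sigma_k=0$ and assume nothing more. For $k>n$ we assume that, for some $\sigma_k\ge0$,
\begin{equation}\tag{KER}\label{KER}
|e^{-t(1+\ii\tau)L_k}f|\le C_0(1+|\tau|)^{\sigma_k}\int_0^\infty(1+s)^{-3/2}e^{-st\bL_k}|f|\,ds,\qquad t>0,\ \tau\in\R.
\end{equation}

Condition \eqref{KER} holds when $L_k$ and $\bL_k$ act on a doubling metric measure space $(Y,\zeta,\mu)$, possibly as a tensor factor, and $e^{-t\bL_k}$ has two-sided Gaussian bounds. To see this, put $T=t(1+\tau^2)$ and $\zeta=\zeta(x,y)$. By \cite[Proposition 4.1]{CCO}, the Gaussian upper bound for $e^{-tL_k}$ implies that the kernel of $e^{-t(1+\ii\tau)L_k}$ is at most $C(1+|\tau|)^{D}\mu(B(x,\sqrt T))^{-1}e^{-c\zeta^2/T}$, for some $D$. By doubling, this is at most $C(1+|\tau|)^{D+1}$ times
$$\frac{1}{\mu(B(x,\sqrt t+\zeta))}\,\frac{\sqrt t}{\sqrt t+\zeta}.$$
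The range $s\approx1+\zeta^2/t$ contributes at least a constant times this quantity to the kernel of the integral in \eqref{KER}. Thus Laplacians, sub-Laplacians on stratified groups and Schr\"odinger operators on $\R^N$ with non-negative potentials are all allowed.

Positive operators are extended to non-negative measurable functions by monotone convergence. This preserves symmetry and commutation. If $P$ is positive and $P1\le1$, then
\begin{equation}\label{eq:CS}
(P|a|)^2\le P\Big(\frac{|a|^2}{b}\Big)\,Pb,\qquad P(V(g))\le V(Pg),
\end{equation}
for $b>0$, $g\ge0$, and concave $V\colon[0,\infty)\to\R_+$.

Fix $0<\alpha\le1/4$ and put $t_j=2^{j/\alpha}$ for $j\in\Z$. By Kato's formula \cite{Ka}, the function $(1+2^j\la^\alpha)^{-1}$ is the Laplace transform of the decreasing probability density
$$r_j(s)=\frac{\sin\pi\alpha}{\pi}\int_0^\infty\frac{e^{-s\xi}\,d\xi}{2^{-j}\xi^{-\alpha}+2\cos\pi\alpha+2^j\xi^\alpha},\qquad s>0.$$
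We also use the probability density $\tilde r_j(s)=\alpha t_j^\alpha(t_j+s)^{-1-\alpha}$. Both are dilates by $t_j$ of the densities with $j=0$, and both vanish for $s<0$.

\begin{lem}\label{lem:dens}
There is $C_1=C_1(\alpha)$ such that, for all $j\le i$,
\begin{enumerate}
\item[(i)] $\frac12r_j\le r_{j-1}\le2r_j$ and $\tilde r_j\le C_1r_j$;
\item[(ii)] $\tilde r_i\le2^{i-j}\tilde r_j$, and $\tilde r_i(\cdot-s')\le4\tilde r_i$ for $0\le s'\le t_i$;
\item[(iii)] $r_j*\tilde r_i\le(1+C_12^{j-i})\tilde r_i$.
\end{enumerate}
\end{lem}
\begin{proof}
The first part of (i) holds because $\cos\pi\alpha>0$. Restricting the integral to $\xi\le(1+s)^{-1}$ gives $r_0(s)\ge c(1+s)^{-1-\alpha}$, which is the second part. Item (ii) is read off from the formula for $\tilde r_i$.

In (iii) we may take $i=0$. The formula for $r_j$ gives $r_j(s)\le C2^js^{-1-\alpha}$, so
\begin{align*}
\frac{r_j*\tilde r_0(s)}{\tilde r_0(s)}&=\int_0^sr_j(s')\Big(1-\frac{s'}{1+s}\Big)^{-1-\alpha}ds'\\
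&\le1+\frac{C2^j}{(1+s)^{\alpha}}\int_0^{s/(1+s)}\tau^{-1-\alpha}\big[(1-\tau)^{-1-\alpha}-1\big]\,d\tau.
\end{align*}
The last integral is at most $C(1+s)^\alpha$.
\end{proof}

For a single operator $L$ with majorant $\bL$ we set
\begin{gather*}
J_j=(I+2^jL^\alpha)^{-1},\qquad D_j=J_{j-1}-J_j,\\
P_j=(I+2^j\bL^{\alpha})^{-1},\qquad Q_j=\tfrac12(I+P_j),\qquad \tilde P_j=\int_0^\infty\tilde r_j(s)e^{-s\bL}\,ds.
\end{gather*}
The operators $P_j,Q_j,\tilde P_j$ are positive, symmetric and contractive on $L^1$ and $L^\infty$. By \eqref{DOM} and Lemma \ref{lem:dens}(i), for every set $\Omega$,
\begin{equation}\label{eq:harn}
|J_ja|\le P_j|a|,\quad |D_ja|\le P_j|a|,\quad P_j\le2P_{j+1},\quad 1-P_j\one_\Omega\le2(1-P_{j+1}\one_\Omega).
\end{equation}
Partial fractions give, for $i\ge j$,
\begin{equation}\label{eq:chain}
J_jJ_{j-1}=J_j-D_j,\qquad P_j=Q_jP_{j-1},\qquad Q_{j+1}\cdots Q_i=2^{j-i}I+(1-2^{j-i})P_i.
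\end{equation}

For a system and $j\in\Z^d$, we write $P_j^k$ for the operator $P_{j_k}$ built from $\bL_k$. The symbols $P_j$, $P_j^{<k}$, $P_j^{>k}$ and $P_j^{\ne k}$ denote the products of these operators over all indices and over the indicated ones. The same convention applies to $D$ and $\tilde P$. Finally, $t_j=(t_{j_1},\ldots,t_{j_d})$ and $\tilde r_j(s)=\prod_k\tilde r_{j_k}(s_k)$.

\section{General endpoint theorems}\label{sec:gen}

Throughout this section we assume \eqref{DOM}, and \eqref{KER} for $k>n$. For $\rho\in\R_+^d$, let $H^\rho$ be the Sobolev space on $\R^d$ with norm $\|\prod_k(1+|s_k|)^{\rho_k}\widehat F(s)\|_2$. Fix a non-zero $\psi\in C_c^\infty(\R_+^d)$.

\begin{defi}
Let $m$ be bounded and continuous on $\Cp^n\times\R_+^l$, and holomorphic in the first $n$ variables. For $\varepsilon\in\{-1,1\}^n$, let
$$m_\varepsilon(\la)=m(\ii\varepsilon_1\la_1,\ldots,\ii\varepsilon_n\la_n,\la_{n+1},\ldots,\la_d),\qquad\la\in\R_+^d,$$
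be its boundary values. We say that $m$ satisfies the Marcinkiewicz condition of order $\rho$ if
$$\|m\|_{Mar,\rho}:=\max_\varepsilon\sup_{t\in\R_+^d}\|\psi\,m_\varepsilon(t\,\cdot)\|_{H^\rho}<\infty.$$
\end{defi}

Different choices of $\psi$ give equivalent norms. For integer $\rho$ this is the condition of \cite{W}, with all the angles equal to $\pi/2$. If all $\rho_k>1/2$, then $\|m\|_\infty\le C\|m\|_{Mar,\rho}$, by the Sobolev embedding and the maximum principle.

\begin{thm}\label{thm:main}
Let $\rho_k>\sigma_k+1/2$ for $k=1,\ldots,d$. For every $f\in L^1\cap L^2$ and $\beta>0$ there is a set $G\subset X$ such that
\begin{equation}\label{eq:main}
\nu(X\setminus G)+\frac1{\beta^2}\int_G|m(L)f|^2\,d\nu\le C\int\Phi_{d-1}\Big(\frac{|f|}{\beta}\Big)
\end{equation}
for all $m$ with $\|m\|_{Mar,\rho}\le1$. In particular, \eqref{eq:intro} holds for these $m$. The constant depends only on $d,\rho,\sigma,C_0$, and only on $d$ and $\rho$ when $l=0$.
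\end{thm}

\begin{remark1}
By density, $m(L)$ extends to all $f$ with $\int\Phi_{d-1}(|f|)<\infty$, and \eqref{eq:intro} persists. Since $G$ does not depend on $m$, averaging over signs gives the same estimate for $(\sum_i|m_i(L)f|^2)^{1/2}$, whenever all finite sums $\sum\pm m_i$ have norm at most $1$.
\end{remark1}
\begin{remark2}
For $l=0$, Cauchy's formula shows that the theorem applies to all bounded holomorphic functions on a poly-sector of angle greater than $\pi/2$. Examples are $\prod_k\la_k^{\ii u_k}$ and the sums
$$\sum_{j\in\Z^d}a_j\prod_k\frac{2^{j_k}\la_k}{(1+2^{j_k}\la_k)^2}$$
with arbitrary bounded coefficients $a_j$.
\end{remark2}

We first derive a corollary and discuss sharpness.

\begin{cor}\label{cor:Lp}
Let $\rho$ be as in Theorem \ref{thm:main} and let $\|m\|_{Mar,\rho}\le1$. Then
$$\|m(L)\|_{p\to p}\le C\max\Big(p,\frac p{p-1}\Big)^d,\qquad1<p<\infty,$$
and $\int_\Gamma|m(L)f|\,d\nu\le C\nu(\Gamma)+C\int\Phi_d(|f|)$ for every measurable set $\Gamma$.
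\end{cor}
\begin{proof}
Split $f$ at height $\beta$. Using \eqref{eq:intro} for the large part and the $L^2$ bound for the small part, we get
$$\nu\{|m(L)f|>2\beta\}\le C\int_{\{|f|>\beta\}}\Phi_{d-1}\Big(\frac{|f|}\beta\Big)+\frac C{\beta^2}\int_{\{|f|\le\beta\}}|f|^2.$$
Integration over $\beta>1$ gives the second assertion. For $1<p\le3/2$, integrate against $\beta^{p-1}d\beta$ and use $\int_1^\infty t^{-p-1}\Phi_{d-1}(t)\,dt\le C(p-1)^{-d}$. The other values of $p$ follow by duality and interpolation, since $\overline{m(\bar\la)}$ satisfies the same hypothesis.
\end{proof}

\begin{pro}
In \eqref{eq:intro}, $\Phi_{d-1}$ cannot be replaced by a function $\Phi$ with $\Phi(0)=0$ and $\liminf_{t\to\infty}\Phi(t)/\Phi_{d-1}(t)=0$. The exponent $d$ in the $L^p$ bound of Corollary \ref{cor:Lp} cannot be lowered. For no $\varphi<\pi/2$ does \eqref{eq:intro} hold uniformly over all sub-Markovian systems and all $m$ in the unit ball of $H^\infty(\{|\arg z|<\varphi\}^d)$.
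\end{pro}
\begin{proof}
Take $L_k=-\partial_k^2$ on $\R^d$, $m(\la)=\prod_k\la_k^{\ii}$, and $f=\one_{[-1,1]^d}$. The kernel of $m(L)$ is a non-zero multiple of $\prod_k|x_k|^{-1-2\ii}$. Hence $|m(L)f(x)|\ge c\prod_k|x_k|^{-1}$ when all $|x_k|$ are large. It follows that $|\{|m(L)f|>\beta\}|\ge c\,\Phi_{d-1}(1/\beta)$ for small $\beta$, and that $\|m(L)f\|_p\ge c(p-1)^{-d}$ as $p\to1$.

For the last claim, let $\mL$ be the Ornstein--Uhlenbeck operator, $L_k=t\mL$ for all $k$, and $m(\la)=c(\la_1-e^{\ii\varphi'})^{-1}$ with $\varphi<\varphi'<\pi/2$. By interpolation, \eqref{eq:intro} would make $m(t\mL)$ bounded on $L^p$ uniformly in $t$, for every $1<p<2$. By \cite[Theorem 3.5]{HMM}, such a multiplier extends holomorphically to the sector of angle $\phi_p^*$. This is false for $p$ near $1$.
\end{proof}

The proof of Theorem \ref{thm:main} needs two lemmas about a single operator, so for the moment $j\in\Z$. Given $g\ge0$, call a sequence $(W_j)$ of non-negative functions \emph{admissible} if
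$$W_j\ge P_jg,\qquad W_{j-1}\ge Q_jW_j,\qquad j\in\Z.$$
There is a smallest admissible sequence $(S_jg)$, the Snell envelope. It is the increasing limit, as $N\to\infty$, of the sequences given by $W_N=P_Ng$ and $W_{j-1}=\max(P_{j-1}g,Q_jW_j)$ for $j\le N$. We put
$$\mS g=\sup_jS_jg.$$
By minimality, $\mS$ is monotone and sublinear, and $\mS1\le1$.

\begin{lem}\label{lem:snell}
Let $g\ge0$ and $\beta>0$.
\begin{enumerate}
\item[(i)] If $R$ is a positive operator commuting with all $P_j$, then $\mS(Rg)\le R\,\mS g$.
\item[(ii)] $\nu\{\mS g>\beta\}\le10\|g\|_1/\beta$.
\item[(iii)] If $\Omega\supset\{\mS g>\beta\}$, then
$$\sum_jP_j\Big[\one_{\{P_jg>2\beta\}}\,(1-P_j\one_\Omega)\Big]\le8.$$
\end{enumerate}
\end{lem}
\begin{proof}
For (i), note that $(RS_jg)$ is admissible for $Rg$.

For (ii), let $\Gamma=\{\sup_jP_jg\le\beta\}$. Since $r_j$ is decreasing, $P_j$ is an average of ergodic means of $e^{-s\bL}$. Hopf's maximal inequality \cite[VIII.7]{DS} therefore gives $\nu(X\setminus\Gamma)\le\|g\|_1/\beta$.

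Put $v_j=(P_jg-\beta)_+$. The sequence $W_j=\beta+\sum_{i\ge j}Q_{j+1}\cdots Q_iv_i$ is admissible. All $v_i$ vanish on $\Gamma$, so \eqref{eq:chain} yields
$$\mS g\le\beta+\sum_iP_iv_i\qquad\text{on }\Gamma.$$
We have $Q_{i+1}v_i\ge v_{i+1}$ everywhere. On $\Gamma$ we have $P_iv_i\le2P_{i+1}v_i=4(Q_{i+1}v_i-v_{i+1})$. Thus
$$\sum_i\int_\Gamma P_iv_i\le4\sum_i\Big(\int v_i-\int v_{i+1}\Big)\le4\|g\|_1.$$
Hence $\nu\{\mS g>2\beta\}\le5\|g\|_1/\beta$, which is (ii).

For (iii), put $z_j=\min(1,S_jg/(2\beta))$. Then $z_j\ge Q_{j+1}z_{j+1}$ and $z_{j+1}\le\frac12(1+\one_\Omega)$. The second inequality and \eqref{eq:harn} give
$$Q_{j+1}z_{j+1}\le\tfrac12+\tfrac14(1+P_{j+1}\one_\Omega)\le1-\tfrac18(1-P_j\one_\Omega).$$
Since $z_j=1$ where $P_jg>2\beta$, the function in square brackets is at most $8(z_j-Q_{j+1}z_{j+1})$. Its image under $P_j$ is at most $8(P_jz_j-P_{j+1}z_{j+1})$, and the sum telescopes.
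\end{proof}

\begin{lem}\label{lem:square}
Let $a\in L^2$ and $0\le g\in L^2$.
\begin{enumerate}
\item[(i)] Let $U,V\colon[0,\infty)\to\R_+$, with $U$ non-decreasing, $V\in C^2$, $V''<0$, and $V+(V')^2/|V''|\le U$. Then
$$\sum_j\int\frac{|D_ja|^2}{U(P_jg)}\le8\int\frac{|a|^2}{V(g)}.$$
\item[(ii)] Let $q_j$ and $q$ be bounded functions with $q_j\ge q>0$ and $\max(q_{j-1},P_jq_{j-1})\le q_j$. Then
$$\sum_j\int\frac{|D_ja|^2}{q_j}\,(1+P_jg)\le2\int\frac{|a|^2}{q}\,(1+\mS g).$$
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that non-negative functions $\Psi,\Psi_j,\Delta_j$ satisfy
\begin{equation}\label{eq:diss}
\Psi_j+\Delta_j\le Q_j\Psi_{j-1},\qquad\Psi_j\le P_j\Psi.
\end{equation}
We claim that, for every $w\ge0$,
\begin{equation}\label{eq:sumdiss}
\sum_j\int\Delta_j(1+P_jw)\le2\int\Psi\,(1+\mS w).
\end{equation}
Indeed, $W_j=1+S_jw$ satisfies $Q_jW_j\le W_{j-1}$. By symmetry,
$$\int\Psi_jW_j+\int\Delta_jW_j\le\int\Psi_{j-1}W_{j-1}.$$
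Iterating, we get $\sum_{j>i}\int\Delta_jW_j\le\int\Psi_iW_i\le\int\Psi\,P_iW_i$. Since $P_iW_i\le2Q_iW_i\le2(1+\mS w)$, the claim follows on letting $i\to-\infty$.

In both parts we use the functions $a_\pm=J_ja\pm D_ja$. By \eqref{eq:chain}, $a_+=J_{j-1}a$ and $a_-=J_ja_+$.

We begin with (ii). Put $\Psi_j=|J_ja|^2/q_j$ and $\Psi=|a|^2/q$. Since $P_jq\le q_j$, \eqref{eq:CS} gives $\Psi_j\le P_j\Psi$. In the same way $P_j\Psi_{j-1}\ge|a_-|^2/q_j$, while $\Psi_{j-1}\ge|a_+|^2/q_j$. By the parallelogram law,
$$Q_j\Psi_{j-1}\ge\frac{|a_+|^2+|a_-|^2}{2q_j}=\Psi_j+\frac{|D_ja|^2}{q_j}.$$
Now \eqref{eq:sumdiss} with $w=g$ gives (ii).

For (i), let $B(x,y)=|x|^2/V(y)$ on $\mathbb{C}\times[0,\infty)$. Its second derivative in the direction $(x',y')$ is
$$B''=\frac2V\Big|x'-\frac{V'}Vxy'\Big|^2+\frac{|V''|}{V^2}|xy'|^2.$$
By the Cauchy--Schwarz inequality, $|x'|^2\le B''\,(V/2+(V')^2/|V''|)\le B''\,U$. We apply Taylor's formula on the segment with endpoints $(x\pm x',y\pm y')$, where $|y'|\le y$. Keeping only the half on which the second coordinate is at most $y$, we obtain
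\begin{equation}\label{eq:twopoint}
\tfrac12B(x+x',y+y')+\tfrac12B(x-x',y-y')\ge B(x,y)+\frac{|x'|^2}{4U(y)}.
\end{equation}
Put $\Psi_j=B(J_ja,P_jg)$ and $\Psi=B(a,g)$. Let $g_+=P_{j-1}g$ and $g_-=P_jg_+$; their mean is $P_jg$. Both inequalities in \eqref{eq:CS} together give $\Psi_j\le P_j\Psi$ and $P_j\Psi_{j-1}\ge B(a_-,g_-)$. Also $\Psi_{j-1}=B(a_+,g_+)$. So \eqref{eq:twopoint} gives \eqref{eq:diss} with $\Delta_j=|D_ja|^2/(4U(P_jg))$, and we conclude by \eqref{eq:sumdiss} with $w=0$.
\end{proof}

We return to systems, so that from now on $j\in\Z^d$. Let $\mS_k$ be the operator $\mS$ built from $\bL_k$. Splitting $g$ at height $\beta$ in Lemma \ref{lem:snell}(ii) gives
$$\nu\{\mS_kg>2\beta\}\le\frac{10}\beta\int_{\{g>\beta\}}g.$$
Integrating this inequality, we see that each $\mS_k$ is bounded on $L^2$ and that
$$\int_{\{\mS_kg>2\beta\}}\Phi_i(\mS_kg)\le C_{i,\beta}\int_{\{g>\beta\}}\Phi_{i+1}(g),\qquad i\ge0.$$
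As in \cite{Fa}, iteration yields
\begin{equation}\label{eq:fava}
\nu\{\mS_d\cdots\mS_1g>1\}\le C_d\int\Phi_{d-1}(g).
\end{equation}

Fix $f\in L^1\cap L^2$ and define
$$w_0=|f|,\qquad w_k=\mS_kw_{k-1},\qquad\Omega=\{w_d>1\},\qquad u_j^k=P_j^{>k}w_k.$$
Thus $u_j:=u_j^0=P_j|f|$ and $u_j^d=w_d$, and $u_j^k$ depends only on $j_{k+1},\ldots,j_d$. For $g=P_j^{>k}w_{k-1}$, Lemma \ref{lem:snell}(i) gives
\begin{equation}\label{eq:link}
P_j^kg=u_j^{k-1},\qquad\mS_kg\le u_j^k.
\end{equation}
The next proposition contains the two square function estimates on which the theorem rests.

\begin{pro}\label{pro:key}
With the notation above, the following hold.
\begin{enumerate}
\item[(i)] We have
$$\sum_{j\in\Z^d}\int\frac{|D_jf|^2}{1+u_j}\,(1-P_j\one_\Omega)\le C_d\int\Phi_{d-1}(|f|).$$
\item[(ii)] Let $q_j$, $j\in\Z^d$, be bounded functions with $q:=\inf_jq_j>0$, and suppose that
\begin{equation}\label{eq:mono}
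\max\big(q_{j-\mathbf e_k},\,P_j^kq_{j-\mathbf e_k}\big)\le q_j,\qquad k=1,\ldots,d,
\end{equation}
where $\mathbf e_k$ are the coordinate vectors. Then, for $h\in L^2$,
$$\sum_{j\in\Z^d}\int\frac{|D_jh|^2}{q_j}\,(1+u_j)\le2^d\int\frac{|h|^2}{q}\,(1+w_d).$$
\end{enumerate}
\end{pro}
\begin{proof}
For (ii), let $q_j^k$ be the infimum of $q_j$ over $j_1,\ldots,j_k$, with $q_j^0=q_j$. The family $q^{k-1}$ inherits \eqref{eq:mono} in the $k$-th index. By Lemma \ref{lem:square}(ii) and \eqref{eq:link},
$$\sum_{j_k}\int\frac{|D_j^{>k-1}h|^2}{q_j^{k-1}}(1+u_j^{k-1})\le2\int\frac{|D_j^{>k}h|^2}{q_j^k}(1+u_j^k).$$
Applying this for $k=1,\ldots,d$ gives (ii).

For (i), put
$$F_j=\frac{|D_jf|^2}{1+u_j},\qquad F_j^k=\frac{|D_j^{\ne k}f|^2}{1+P_j^{\ne k}|f|}.$$
The function $F_j^k$ does not depend on $j_k$. We write $\sum^{(k)}$ for summation over the other $d-1$ indices. We first show that
\begin{equation}\label{eq:entropy}
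\sum_j\int\frac{F_j}{(1+u_j)^{1/2}}+\sum_{k=1}^d\sum\nolimits^{(k)}\int F_j^k\le C_d\int\Phi_{d-1}(|f|).
\end{equation}
Let $V_i(y)=x/\log^ix$, where $x=e^{2d+2}+y$ and $0\le i\le d$. For $i\ge1$ we have
$$0<V_i'\le\log^{-i}x,\qquad -V_i''\ge\frac{1}{2x\log^{i+1}x}.$$
Hence Lemma \ref{lem:square}(i) applies with $V=V_i$ and $U=3V_{i-1}$. Note that $V_0(y)\approx1+y$. Using the lemma once in each of the $d-1$ indices, we get
$$\sum\nolimits^{(k)}\int F_j^k\le C_d\int\frac{|f|^2}{V_{d-1}(|f|)}\le C_d\int\Phi_{d-1}(|f|).$$
The lemma also applies with $V=(1+y)+(1+y)^{1/2}$ and $U=11(1+y)^{3/2}$. This gives
$$\sum_{j_1}\int F_j(1+u_j)^{-1/2}\le88\int F_j^1,$$
and \eqref{eq:entropy} follows.

Now define
$$\Omega_j^k=\{u_j^k>2^{d-k}\},\qquad\xi_j^k=\one_{\Omega_j^{k-1}}\big(1-P_j^k\one_{\Omega_j^k}\big).$$
Then $\Omega_j^d=\Omega$, and $\Omega_j^k$ does not depend on $j_k$. By \eqref{eq:link} and Lemma \ref{lem:snell}(iii) with $\beta=2^{d-k}$,
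\begin{equation}\label{eq:cross}
\sum_{j_k}P_j^k\xi_j^k\le8.
\end{equation}
We have $P_j^k\one_{\Omega_j^k}\ge\one_{\Omega_j^{k-1}}-\xi_j^k$. Apply $P_j^{<k}$ to this inequality and combine the results for $k=d,\ldots,1$. This gives
\begin{equation}\label{eq:split}
1-P_j\one_\Omega\le\one_{\{u_j\le2^d\}}+\sum_{k=1}^dP_j^{<k}\xi_j^k.
\end{equation}
The contribution of the first term to the sum in (i) is controlled by \eqref{eq:entropy}. For the others, \eqref{eq:CS} and \eqref{eq:harn} give $F_j\le P_j^kF_j^k$. By symmetry, commutation and \eqref{eq:cross},
$$\sum_{j_k}\int F_j\,P_j^{<k}\xi_j^k\le\int F_j^k\;P_j^{<k}\Big(\sum_{j_k}P_j^k\xi_j^k\Big)\le8\int F_j^k.$$
Summing over the remaining indices and using \eqref{eq:entropy} proves (i).
\end{proof}

It remains to decompose the multiplier. We now choose $0<\alpha\le1/4$ so that $\rho_k\ge\sigma_k+1/2+\alpha$ for all $k$.

\begin{lem}\label{lem:decomp}
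If $\|m\|_{Mar,\rho}\le1$, then $m(L)$ is the strong limit on $L^2$, as $N\to\infty$, of the sums $\sum_{j\in\{-N,\ldots,N\}^d}D_jK_jD_j$. Here the $K_j$ are bounded operators which satisfy
\begin{equation}\label{eq:K}
|K_j^*H|^2\le C\int_{\R_+^d}\big(e^{-\langle t_js,\bL\rangle}|H|\big)^2\prod_{k=1}^d(1+s_k)^{-1-2\alpha}\,ds,\qquad H\in L^2.
\end{equation}
\end{lem}
\begin{proof}
In one variable, $D_j=D(t_jL)$ with $D(z)=z^\alpha(1+z^\alpha)^{-1}(2+z^\alpha)^{-1}$. Fix an integer $M>\max_k\rho_k+2$. For $k\le n$, let
$$\varphi_k(z)=\Big(1-\Big(\frac z{1+z}\Big)^M\Big)^M.$$
For $k>n$, let $\varphi_k\in C_c^\infty([0,\infty))$ be equal to $1$ near $0$. Put
$$\theta_k(z)=\frac{\varphi_k(z)-\varphi_k(2^{1/\alpha}z)}{D(z)^2},\qquad m_j(\la)=m(\la/t_j)\prod_k\theta_k(\la_k).$$
The sums telescope, so
$$m(\la)=\sum_jm_j(t_j\la)\prod_kD(t_{j_k}\la_k)^2,\qquad\la\in\R_+^d,$$
and the cubical partial sums are uniformly bounded.

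For $k>n$ we have $\theta_k\in C_c^\infty(\R_+)$. For $k\le n$, the function $\theta_k$ is holomorphic in $|\arg z|<3\pi/4$, and is bounded there by $C\min(|z|,|z|^{-1})^{M-1}$. Consider
$$y\longmapsto m_j(\ii y_1,\ldots,\ii y_n,y_{n+1},\ldots,y_d)\,e^{y_{n+1}+\cdots+y_d},$$
extended by zero to $\R^d$. Decompose it smoothly into pieces on which $|y_k|\approx2^{i_k}$. A dilation by $2^{i}$ changes the $H^\rho$ norm by a factor of at most $\prod_k2^{|i_k|(\rho_k+1)}$. By Cauchy's estimates for $\theta_k$, each piece therefore has $H^\rho$ norm at most $C\prod_k2^{|i_k|(\rho_k+2-M)}$. Hence the function lies in $H^\rho$, uniformly in $j$.

For fixed $\la_{n+1},\ldots,\la_d$, the function $m_j$ belongs to the Hardy space $H^2(\Cp^n)$. Fourier inversion, the Paley--Wiener theorem and continuity give
$$m_j(\la)=\int_{\R_+^n\times\R^l}g_j(s)\exp\Big(-\sum_{k\le n}s_k\la_k-\sum_{k>n}(1+\ii s_k)\la_k\Big)ds,$$
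where $\int|g_j(s)|^2\prod_k(1+|s_k|)^{2\rho_k}ds\le C$. Define $K_j$ by substituting $t_jL$ for $\la$ in this integral. By \eqref{DOM} and \eqref{KER},
$$|K_j^*H|\le C\int_{\R_+^d}b_j(s)\,e^{-\langle t_js,\bL\rangle}|H|\,ds,$$
with
$$b_j(s)=\prod_{k>n}(1+s_k)^{-3/2}\int_{\R^l}|g_j(s_1,\ldots,s_n,\tau)|\prod_{k>n}(1+|\tau_k|)^{\sigma_k}\,d\tau.$$
The Cauchy--Schwarz inequality in $\tau$ and the choice of $\alpha$ show that
$$\int_{\R_+^d} b_j(s)^2\prod_k(1+s_k)^{1+2\alpha}ds\le C.$$
The same inequality in $s$ now gives \eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By homogeneity we take $\beta=1$. Let $\Omega=\{w_d>1\}$ as above, and set
$$G=(X\setminus\Omega)\cap\Big\{\sup_j\tilde P_j\one_\Omega\le\tfrac12\Big\}.$$
By Lemma \ref{lem:dens}(i), $\tilde P_j\one_\Omega\le C\mS_d\cdots\mS_1\one_\Omega$. Two applications of \eqref{eq:fava} give
$$\nu(X\setminus G)\le C\nu(\Omega)\le C\int\Phi_{d-1}(|f|).$$

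We next construct weights that satisfy \eqref{eq:mono}. Fix $\epsilon>0$ and put
$$\chi_s=\epsilon+1-e^{-\langle s,\bL\rangle}\one_\Omega,\qquad\pi_j=\int_{\R_+^d}\chi_s\,\tilde r_j(s)\,ds=\epsilon+1-\tilde P_j\one_\Omega.$$
We have $\chi_s\ge\epsilon$ and $e^{-\langle s',\bL\rangle}\chi_s\le\chi_{s+s'}$. So the inequalities between densities in Lemma \ref{lem:dens} imply, for $i\ge j$,
\begin{gather}
\pi_j\le\epsilon+C(1-P_j\one_\Omega),\label{eq:pi1}\\
P_j^k\pi_i\le(1+C_12^{j_k-i_k})\pi_i,\label{eq:pi2}\\
e^{-\langle s',\bL\rangle}\pi_i\le4^d\prod_k2^{i_k-j_k}\,\pi_j,\qquad0\le s'\le t_i.\label{eq:pi3}
\end{gather}
Define
$$q_j=\inf_{i\ge j}c_{i-j}\pi_i,\qquad\text{where}\quad c_i=\prod_{k=1}^d\prod_{N\ge i_k}(1+C_12^{-N}).$$
Here $1\le c_i\le c_0<\infty$ for $i\geq 0$. Thus $q_j\ge\epsilon$ on $X$, and $q_j\ge1/2$ on $G$. For $i\ge j$ we have
$$q_{j-\mathbf e_k}\le c_{i-j+\mathbf e_k}\pi_i,\qquad c_{i-j+\mathbf e_k}(1+C_12^{j_k-i_k})=c_{i-j}.$$
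Together with \eqref{eq:pi2}, this proves \eqref{eq:mono}.

Given $s\in\R_+^d$, choose the least $i\ge j$ with $t_i\ge t_js$. Then $2^{i_k-j_k}\le2(1+s_k)^\alpha$. Since $q_j\le c_0\pi_i$, \eqref{eq:pi3} gives
$$e^{-\langle t_js,\bL\rangle}q_j\le C\prod_k(1+s_k)^\alpha\,\pi_j.$$
Inserting this bound and \eqref{eq:CS} into \eqref{eq:K}, we obtain
\begin{equation}\label{eq:Kw}
|K_j^*H|^2\le C\,\pi_j\,\tilde P_j\Big(\frac{|H|^2}{q_j}\Big).
\end{equation}
Moreover, $\tilde P_j(1+u_j)\le C(1+u_j)$, by Lemma \ref{lem:dens}(iii) with $i=j$ and Lemma \ref{lem:dens}(i).

Let $h\in L^2$ vanish outside $G$, and let $j$ range over a finite set. By the Cauchy--Schwarz inequality and \eqref{eq:Kw},
\begin{align*}
\Big(\sum_j|\langle D_jf,K_j^*D_jh\rangle|\Big)^2
&\le\Big(\sum_j\int\frac{|D_jf|^2}{1+u_j}\,\pi_j\Big)\Big(\sum_j\int\frac{|K_j^*D_jh|^2}{\pi_j}\,(1+u_j)\Big)\\
&\le C\Big(\sum_j\int\frac{|D_jf|^2}{1+u_j}\,\pi_j\Big)\Big(\sum_j\int\frac{|D_jh|^2}{q_j}\,(1+u_j)\Big).
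\end{align*}
On $G$ we have $w_d\le1$ and $\inf_jq_j\ge1/2$. By Proposition \ref{pro:key}(ii), the last factor is at most $2^{d+2}\|h\|_2^2$. By \eqref{eq:pi1} and Proposition \ref{pro:key}(i), the first factor is at most
$$C\int\Phi_{d-1}(|f|)+\epsilon\sum_j\|D_jf\|_2^2.$$
We let $\epsilon\to0$ and then pass to the limit in Lemma \ref{lem:decomp}. This gives
$$|\langle m(L)f,h\rangle|^2\le C\|h\|_2^2\int\Phi_{d-1}(|f|),$$
and \eqref{eq:main} follows by duality. Finally, \eqref{eq:intro} follows from \eqref{eq:main} and Chebyshev's inequality.
\end{proof}

\section{Weak type $(1,1)$ for the system $(\mL,A)$}\label{sec:OA}

Let $\mL=-\frac12\Delta+\langle x,\nabla\rangle$ act on $L^2(\R^N,\gamma)$, where $d\gamma=\pi^{-N/2}e^{-|x|^2}dx$. We keep the assumptions of \cite[Section 4]{W} on the second operator. Namely, $(Y,\zeta,\mu)$ is a doubling metric measure space of infinite measure, and $R\mapsto\mu(B(x',R))$ is continuous and tends to $0$ as $R\to0$. The operator $A$ is non-negative, self-adjoint and injective on $L^2(Y,\mu)$, and generates a symmetric contraction semigroup. Its heat kernel $p_t$ is continuous and satisfies, for some $\delta_0>0$,
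\begin{gather*}
0\le p_t(x',y')\le\frac{Ce^{-c\zeta(x',y')^2/t}}{\mu(B(x',\sqrt t))},\\
|p_t(x',y')-p_t(x',y'')|\le\frac{C\,(\zeta(y',y'')/\sqrt t)^{\delta_0}}{\mu(B(x',\sqrt t))}.
\end{gather*}
The second bound is assumed to hold with the extra factor $e^{-c\zeta(x',y')^2/t}$ when $2\zeta(y',y'')\le\zeta(x',y')$.

We regard $\mL$ and $A$ as operators on $\R^N\times Y$. For $\kappa\in L^\infty(\R_+)$, put
$$m_\kappa(\la,a)=\la\int_0^\infty e^{-t(\la+a)}\kappa(t)\,dt.$$
No smoothness of $\kappa$ is assumed, so these multipliers are not covered by Theorem \ref{thm:main}. The following result answers the question posed before \cite[Theorem 4.1]{W}.

\begin{thm}\label{thm:OA}
For all $f\in L^1\cap L^2(\gamma\otimes\mu)$ and $\beta>0$,
$$(\gamma\otimes\mu)\{|m_\kappa(\mL,A)f|>\beta\}\le\frac{C\|\kappa\|_\infty}{\beta}\,\|f\|_{L^1(\gamma\otimes\mu)}.$$
\end{thm}

By strong convergence in $L^2$, we may assume that $\kappa$ has compact support in $\R_+$. With respect to $\gamma$, the kernel of $e^{-t\mL}$ is $e^{|x|^2}k_t(x,y)$, where
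$$k_t(x,y)=(1-r^2)^{-N/2}\exp\Big(-\frac{|x-ry|^2}{1-r^2}\Big),\qquad r=e^{-t}.$$
We use two facts from \cite[Lemma 4.2 and Proposition 4.4]{W}. First, with respect to $\gamma\otimes\mu$ the operator $m_\kappa(\mL,A)$ has the kernel
$$-e^{|x|^2}\int_0^\infty\kappa(t)\,\partial_tk_t(x,y)\,p_t(x',y')\,dt.$$
Second, restricting this kernel to the local region $|x-y|\le2/(1+|x|+|y|)$ gives an operator of weak type $(1,1)$, with constant at most $C\|\kappa\|_\infty$. It remains to treat the operator $T^{glob}$ given by the complementary region $\mathcal G$.

For lower semicontinuous $g\ge0$ on $\R^N$, define
$$\|g\|_*=\int_{S^{N-1}}\sup_{R>0}\,(1+R)^{N-2}g(R\omega)\,d\omega.$$
Unlike the weak $L^1$ quasinorm, this functional satisfies Minkowski's inequality, so it can be integrated over $Y$. The argument along rays in the next lemma is familiar from \cite{GMST1}.

\begin{lem}\label{lem:ray}
\begin{enumerate}
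\item[(i)] We have $\gamma\{x\colon e^{|x|^2}g(x)>\beta\}\le C\|g\|_*/\beta$.
\item[(ii)] Let $Z\ge0$, $(1+Z)^{-1}\le\delta\le2$ and $\omega_0\in S^{N-1}$. If $g(x)$ is the supremum of $e^{-|x-z|^2/\delta^2}$ over $z\in[Z,3Z]\omega_0$, then $\|g\|_*\le C\delta^{N-1}/(1+Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), fix $\omega$ and let $R_0$ be the infimum of those $R$ for which $e^{R^2}g(R\omega)>\beta$. Then
$$\int_{R_0}^\infty R^{N-1}e^{-R^2}dR\le C(1+R_0)^{N-2}e^{-R_0^2}\le\frac C\beta\sup_R\,(1+R)^{N-2}g(R\omega).$$
Now integrate in $\omega$.

For (ii), let $x=R\omega$. We have
$$|x-z|\ge\tfrac12Z|\omega-\omega_0|,\qquad(1+R)^{N-2}\le C(1+Z)^{N-2}(1+|x-z|)^{|N-2|}.$$
Hence the supremum in $R$ is at most $C(1+Z)^{N-2}\exp(-Z^2|\omega-\omega_0|^2/(8\delta^2))$. The integral of the exponential over the sphere is at most $C\min(1,\delta/Z)^{N-1}\le C(\delta/(1+Z))^{N-1}$.
\end{proof}

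\begin{proof}[Proof of Theorem \ref{thm:OA}]
Divide $\R_+$ into the intervals $[2^{-i},2^{1-i}]$ and $[i,i+1]$, $i\ge1$. For each such interval $I$, put
$$p_I=\sup_{t\in I}p_t,\qquad h_I(x,y)=\one_{\mathcal G}(x,y)\int_I|\partial_tk_t(x,y)|\,dt.$$
The Gaussian bound and doubling give $\int p_I(x',y')\,d\mu(x')\le C$. Moreover,
$$|T^{glob}f(x,x')|\le\|\kappa\|_\infty e^{|x|^2}\sum_I\iint h_I(x,y)\,p_I(x',y')\,|f(y,y')|\,d\gamma(y)\,d\mu(y').$$
Apply Lemma \ref{lem:ray}(i) for each fixed $x'$, then Minkowski's inequality, and integrate in $x'$. This reduces the theorem to the estimate
\begin{equation}\label{eq:goal}
\sup_{y\in\R^N}\sum_I\|h_I(\cdot,y)\|_*<\infty.
\end{equation}

We have
\begin{equation}\label{eq:logder}
\partial_r\log k_t=\frac{Nr+2\langle x-ry,y\rangle}{1-r^2}-\frac{2r|x-ry|^2}{(1-r^2)^2}.
\end{equation}
This is a polynomial in $r$ of degree at most three, divided by $(1-r^2)^2$. As in \cite{GMST2}, it follows that $k_t$ is monotone on each of at most four subintervals of $I$, so that $h_I\le4\cdot\one_{\mathcal G}\sup_{t\in I}k_t$. Fix $y$, and write $z=e^{-t}y$ and $b=1+|y|$.

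First let $I=[\tau,2\tau]$ with $\tau\le1/2$. Put $Z=|y|/e$ and $\delta=\max(\sqrt{8\tau},(1+Z)^{-1})$. For $t\in I$ we have $|z|\in[Z,3Z]$ and
$$k_t(x,y)\le C\tau^{-N/2}e^{-|x-z|^2/(8\tau)}e^{-|x-z|^2/\delta^2}.$$
If $\tau b^2\ge1/4$, then $\delta\approx\sqrt\tau$, and Lemma \ref{lem:ray}(ii) gives
$$\|h_I(\cdot,y)\|_*\le C(\tau b^2)^{-1/2}.$$
If $\tau b^2<1/4$, then $\delta\approx1/b$ and $|y-z|\le2\tau b\le1/(2b)$. On $\mathcal G$ we have $|x-y|\ge1/b$, and hence $|x-z|\ge1/(2b)$. Lemma \ref{lem:ray}(ii) now gives
$$\|h_I(\cdot,y)\|_*\le C(\tau b^2)^{-N/2}e^{-1/(32\tau b^2)}.$$
These bounds are summable over dyadic $\tau$, uniformly in $b$.

Next let $I=[i,i+1]$, and put $Z_i=e^{-i-1}|y|$. For $t\in I$ we have $|z|\in[Z_i,3Z_i]$ and $k_t\le Ce^{-|x-z|^2}$. If $Z_i\ge1$, Lemma \ref{lem:ray}(ii) with $\delta=1$ gives $\|h_I(\cdot,y)\|_*\le C/Z_i$. If $Z_i<1$, then \eqref{eq:logder} gives
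$$|\partial_tk_t(x,y)|\le C(e^{-i}+Z_i)e^{-|x|^2/2},$$
so $\|h_I(\cdot,y)\|_*\le C(e^{-i}+Z_i)$. Since $(Z_i)$ is a geometric sequence, the sum over $i$ is bounded uniformly in $y$. This proves \eqref{eq:goal}, and with it the theorem.
\end{proof}

\end{document}
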